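# The torsion burst in random simplicial complexes, and the homology threshold over every field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the torsion burst observed in the Linial–Meshulam process exists, and we determine its size. One step before the first large $d$-cycle appears, the torsion of $H_{d-1}$ has order $\exp((\alpha_d+o(1))\binom nd)$, for an explicit $\alpha_d>0$. We also prove the conjecture of Linial and Peled that the Aronshtam–Linial constant is the top homology threshold for all coefficient rings. Finally, we settle the torsion-freeness conjecture of Łuczak and Peled: it is true below the threshold and false above it.

## 1. Introduction

Fix $d\ge2$. A *face* is a $(d+1)$-subset of $[n]$ and a *ridge* is a $d$-subset. There are $M=\binom n{d+1}$ faces and $N=\binom nd$ ridges. We identify a set $Y$ of faces with the complex obtained by adding the full $(d-1)$-skeleton. Write $h_{\mathbb F}(Y)=\dim H_d(Y;\mathbb F)$, and let $\operatorname{Tor}Y$ be the torsion subgroup of $H_{d-1}(Y;\mathbb Z)$. A *simplex boundary* is a copy of $\partial\Delta_{d+1}$.

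Give the faces independent uniform labels in $[0,1]$, and list them in increasing order as $\sigma_1,\sigma_2,\dots$. Put $Y_m=\{\sigma_1,\dots,\sigma_m\}$. The faces with label at most $c/n$ form the Linial–Meshulam complex $Y(c)$. Define $\lambda_*>0$, $c_*$ and $m_*$ by
$$\frac{\lambda_*(1-e^{-\lambda_*})}{1-e^{-\lambda_*}(1+\lambda_*)}=d+1,\qquad c_*=\frac{\lambda_*}{(1-e^{-\lambda_*})^d},\qquad m_*=\frac{c_*N}{d+1}.\tag{1}$$

### Previous results

Aronshtam and Linial [AL] proved that for $c>c_*$, with high probability (w.h.p.), $H_d(Y(c);\mathbb F)\neq0$ over any field. They conjectured that $c_*$ is the threshold. Linial and Peled [LP] proved this over $\mathbb R$ by spectral methods, and conjectured it for all coefficient rings. In positive characteristic, the best lower bound I know of is the collapsibility threshold [ALLM]. For $d=2$ this is $2.455$, whereas $c_*\approx2.754$.

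Experiments [ŁP, KLNP] show an enormous torsion group appearing briefly near $m_*$. To my knowledge the existence of this *torsion burst* had not been proved. Łuczak and Peled [ŁP] conjectured that $\operatorname{Tor}Y(c)=0$ w.h.p. whenever $|c-c_*|$ is bounded away from zero.

Mod $p$ homology, torsion growth and Cohen–Lenstra statistics have recently been established for determinantal hypertrees [M1, M2, J]. That is a different model, in which complexes are weighted by their torsion.

### New results

**Theorem 1 (all coefficients).**

(a) For fixed $C$, w.h.p. $0\le h_{\mathbb F}(Y)-h_{\mathbb Q}(Y)=o(N)$, uniformly over all fields $\mathbb F$ and all $Y\subseteq Y(C)$.

(b) If $c<c_*$, then w.h.p. every $Y\subseteq Y(c)$ has $\operatorname{Tor}Y=0$, and $H_d(Y)$ is generated by simplex boundaries over every coefficient ring.

Let $\tau$ be the first $m$ for which $H_d(Y_m;\mathbb Q)$ is not generated by simplex boundaries.

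**Theorem 2 (the torsion burst).** There is a constant $\alpha_d>0$, given by (5) below, such that the following hold w.h.p.

(a) Both $\log|\operatorname{Tor}Y_{\tau-1}|$ and $\max_m\log|\operatorname{Tor}Y_m|$ equal $(\alpha_d+o(1))N$.

(b) For fixed $\varepsilon>0$, we have $\operatorname{Tor}Y_m=0$ for all $m\le(1-\varepsilon)m_*$, and $\log|\operatorname{Tor}Y_m|=o(N)$ uniformly for $m\ge(1+\varepsilon)m_*$.

**Theorem 3 (torsion above the threshold).** Fix $c>c_*$. If $d\ge3$, then $|\operatorname{Tor}Y(c)|$ is even w.h.p. If $d=2$, it is even with probability bounded away from zero.

### Method

A dense set of linear relations among ridges is essentially generated by the relations through a bounded number of vertices. These can be specified with $O(N)$ bits, which is few enough for a union bound. It follows that, up to $o(N)$, rank deficiency over any field is explained by counting faces against ridges (§3). This gives Theorem 1.

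For Theorem 2, we show that at time $\tau-1$ such relations cover almost the whole core (§§7–8). The torsion is then a determinant, up to a factor $e^{o(N)}$. The same argument, applied to approximate relations, controls the small singular values (§9). The determinant can therefore be read from the local limit.

## 2. Preliminaries

Constants may depend on all parameters fixed before $n$. Asymptotic statements about random quantities hold in probability. The terms $o_\varepsilon(1)$ and $o_k(1)$ tend to zero when first $n\to\infty$ and then $\varepsilon\to0$ or $k\to\infty$.

For a set $X$ of faces, $\partial_X$ is its boundary matrix, $\operatorname{rank}X$ is the rank of that matrix, and $R(X)$ is the set of ridges of its faces. The *closure* $\operatorname{cl}_{\mathbb F}(X)$ is the set of faces whose boundary lies in the $\mathbb F$-span of the columns of $\partial_X$. A *circuit* is a minimal dependent set of faces.

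For a set $S$ of ridges, let $\langle S\rangle$ be the set of all faces whose ridges all lie in $S$. Put
$$\varphi_Y(S)=|Y\cap\langle S\rangle|-|S|.$$
Counting dimensions gives $\varphi_Y(S)\le h_{\mathbb Q}(Y)\le h_{\mathbb F}(Y)$.

A ridge is *free* in $X$ if it lies in exactly one face of $X$. A round of collapses deletes every face that has a free ridge. We choose one such ridge as the *pivot* of the deleted face. Let $\operatorname{core}_kX$ be what remains after $k$ rounds. The pivots are distinct and lie outside $R(\operatorname{core}_kX)$. Collapses preserve cycles and torsion.

For $c$ in a neighbourhood of $[c_*,\infty)$, let $\beta$ be the largest root of $\beta=1-e^{-c\beta^d}$, and put
$$\lambda=c\beta^d,\qquad f(c)=\frac{\lambda\beta}{d+1},\qquad \rho(c)=1-e^{-\lambda}(1+\lambda).$$
These functions are smooth there, and $(f-\rho)'=\beta^{d+1}/(d+1)$. By (1), $f(c_*)=\rho(c_*)=:\rho_*$. We use three known facts.

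**(LP)** [LP]. For $c<c_*$, w.h.p. $H_d(Y(c);\mathbb Q)$ is generated by simplex boundaries. For $c>c_*$,
$$h_{\mathbb Q}(Y(c))=(f(c)-\rho(c)+o(1))N,\qquad |\operatorname{cl}_{\mathbb Q}Y(c)|=(\beta^{d+1}+o(1))M.$$
In particular $\tau=m_*+o(N)$ and $h_{\mathbb Q}(Y(c_*))=o(N)$.

**(Local)** [ALLM, AL, LP]. Consider the ridge–face incidence graph of $Y(c)$. The bounded-radius neighbourhoods of finitely many distinct ridges are asymptotically independent Galton–Watson trees. In these trees a ridge has $\operatorname{Poisson}(c)$ children and a face has $d$. This has the following standard consequences.

- Counts of locally defined patterns are concentrated.
- For fixed $k$, changing $\varepsilon N$ faces within $Y(C)$ changes $\operatorname{core}_k$ by $o_\varepsilon(1)N$ faces.
- The set $\operatorname{core}_kY(c)$ has $(f(c)+o_k(1))N$ faces and $(\rho(c)+o_k(1))N$ ridges. As $n\to\infty$ and then $k\to\infty$, its incidence graph converges locally to an infinite tree $\mathbb T_c$. In $\mathbb T_c$, faces have degree $d+1$, and the number of children of a non-root ridge is $\operatorname{Poisson}(\lambda)$ conditioned to be positive.

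**(RI)** Restricted invertibility, in the form proved in [SS]. Suppose a real matrix has at most $m$ columns, operator norm at most $1$, and squared Hilbert–Schmidt norm at least $s$. Then it has $\lfloor s/4\rfloor$ columns whose Gram matrix has least eigenvalue at least $s/(4m)$.

### Integer matrices

The product of the nonzero singular values of an integer matrix is at least the absolute value of any nonzero minor of maximal size. In particular it is at least $1$. So, as in [Lü], if the rank is at most $r$ and the squared Hilbert–Schmidt norm is at most $CN$, then
$$\sum_{s>0}\log^+\frac1s\le\sum_{s>0}\log^+s\le\frac r2\log\Big(1+\frac{CN}r\Big).\tag{2}$$

Write $\operatorname{vol}X$ for this product in the case of $\partial_X$. The group $\operatorname{Tor}X$ is the torsion of $\operatorname{coker}\partial_X$, so
$$|\operatorname{Tor}X|\le\operatorname{vol}X\le e^{O(|X|)}.$$

Define the smoothed nullity $H_X(\theta)=N^{-1}\operatorname{tr}\,\theta^2(\theta^2+\partial_X^{\mathsf T}\partial_X)^{-1}$. For $|X|=O(N)$, (2) gives
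$$\int_0^1\Big(H_X(\theta)-\frac{h_{\mathbb Q}(X)}N\Big)\frac{d\theta}\theta=\frac1{2N}\sum_{s>0}\log(1+s^{-2})=O(1).\tag{3}$$

### Small sets expand

The next lemma strengthens the theorem of [ALLM] on small cores. A similar count, using spanning trees with many leaves, appears in [J].

**Lemma 4.** For each $C$ there are $\gamma,\delta_0>0$ such that w.h.p. $Y(C)$ is *good*, meaning:

1. Ridge degrees are at most $\log n$. There are at most $\log n$ simplex boundaries, and they are vertex-disjoint.
2. Every subset $X$ with $|X|\le\delta_0N$ that contains no simplex boundary has at least $\gamma|X|$ free ridges.

*Proof.* First moments give (1). They also show that, for fixed $m_0$, every subset with at most $m_0$ faces has at least as many vertices as faces.

If such a subset has no free ridge, each of its vertices lies in at least $d+1$ faces. Equality must then hold at every vertex, which forces the subset to be a union of simplex boundaries. This proves (2) for $|X|\le m_0$, with $\gamma=\min(1/40,1/m_0)$.

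Call two faces adjacent if they share a ridge. It remains to exclude connected sets $X$ of size $m\in(m_0,\delta_0N]$ with fewer than $m/40$ free ridges. In such a set, at least $39m/40$ faces have three or more neighbours.

Take a spanning tree of $X$ with the maximum number $l$ of leaves. A face $v$ with three or more neighbours is within tree distance $2$ of a face whose tree degree is not $2$. Otherwise, take a non-tree edge $vw$ and the tree path $v,u_1,u_2,\dots,w$. Replacing $u_1u_2$ by $vw$ would increase the number of leaves.

Hence $39m/40\le10l$, and at least $m/20$ leaves have no free ridge. For each of these leaves, choose a neighbour across each ridge. Mark these leaves independently with probability $1/2$, and keep the marked ones with no marked chosen neighbour. This yields a set $B$ of $b=\lceil\kappa m\rceil$ faces, with $\kappa=2^{-d-2}/20$, such that $X\setminus B$ is connected and $B\subseteq\langle R(X\setminus B)\rangle$.

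The expected number of connected $j$-face subsets of $Y(C)$ is at most $NC_1^j$. By Kruskal–Katona, $|\langle R(X\setminus B)\rangle|=O(m^{1+1/d})$. The expected number of possible $X$ is therefore at most
$$NC_1^m\binom{O(m^{1+1/d})}{b}(C/n)^b\le N\big(C_2(m/N)^{\kappa/d}\big)^m.$$
The sum over $m$ is $o(1)$ when $m_0$ is large and $\delta_0$ is small. ∎

Subsets of good complexes are good. In a good complex, over any field, a circuit other than a simplex boundary has more than $\delta_0N$ faces. We call such circuits *large*.

## 3. Cones explain the rank

A *$K$-cone* is a set $\Sigma$ of faces that all meet some set $V$ of at most $K$ vertices. There are at most $4^{KN}$ such sets.

Let $P$ be the set of ridges meeting $V$, so $|P|\le Kn^{d-1}$. For each $e\in R(\Sigma)\setminus P$, choose a face $\sigma_e\in\Sigma$ containing $e$. All other ridges of $\sigma_e$ lie in $P$. We call $\{\sigma_e\}$ the *fan* of $\Sigma$. It is independent over every field, and $\|\partial y\|\ge\|y\|$ for real chains $y$ supported on it.

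**Lemma 5.** Every set $F$ of faces contains a $K$-cone $\Sigma$ with $|F\setminus\langle R(\Sigma)\rangle|\le nN/K$.

*Proof.* Take the faces of $F$ that contain one of $K$ independent uniform vertices. A ridge lying in $xn$ faces of $F$ is missed with probability at most $(1-x)^K$. Since $xn(1-x)^K\le n/K$, summing over ridges proves the claim. ∎

For $L\ge1$, let $\operatorname{cl}^L(X)$ be the set of faces $\sigma$ such that $\partial\sigma=\partial x$ for some $x\in\mathbb R^X$ with $\|x\|\le L$.

**Proposition 6.** Given $C,\varepsilon,K_0$, there are $K,L$ such that w.h.p. the following holds for every $Y\subseteq Y_{CN}$, every field $\mathbb F$ and every $K_0$-cone $\Sigma_0$. There are $K$-cones $\Sigma_0\subseteq\dots\subseteq\Sigma_t$, with $t\le1+1/\varepsilon$ and $\Sigma_{i+1}\subseteq\operatorname{cl}_{\mathbb F}(Y\cup\Sigma_i)$, such that
$$\operatorname{rank}_{\mathbb F}(Y\cup\Sigma_0)\ge|Y|-\varphi_Y(R(\Sigma_t))-3\varepsilon N.\tag{4}$$
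For $\mathbb F=\mathbb R$ we may also require $\Sigma_{i+1}\subseteq\operatorname{cl}^L(Y\cup\Sigma_i)$.

*Proof.* Let $\operatorname{cl}$ denote $\operatorname{cl}_{\mathbb F}$, or $\operatorname{cl}^L$ in the real case.

*Step 1: redundant faces.* We claim there are $\varepsilon'>0$ and $L$, depending only on $C,\varepsilon,d$, with the following property. Suppose $|Y'|\le CN$, $\Sigma'$ is a fan disjoint from $Y'$, and $h_{\mathbb F}(Y'\cup\Sigma')\ge\varepsilon N$. Then some $B\subseteq Y'$ of size $b=\lceil\varepsilon'N\rceil$ satisfies
$$B\subseteq\operatorname{cl}((Y'\setminus B)\cup\Sigma').$$

For $\operatorname{cl}_{\mathbb F}$, extend $\Sigma'$ to a basis and take $B$ outside that basis.

For $\operatorname{cl}^L$, write a cycle as $z=(x,y)\in\mathbb R^{Y'}\oplus\mathbb R^{\Sigma'}$. Then $\|y\|\le\|\partial x\|$. At most $\varepsilon N/2$ squared singular values of $\partial_{Y'}$ exceed $a=2(d+1)C/\varepsilon$. So there is a space $W$ of cycles, of dimension at least $\varepsilon N/2$, on which $\|z\|^2\le(1+a)\|x\|^2$.

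Consider the orthogonal projection onto $W$. Its columns indexed by $Y'$ have total squared norm at least $\varepsilon N/(2+2a)$. By (RI), there is $B\subseteq Y'$ of linear size such that the restriction map $W\to\mathbb R^B$ has a right inverse of bounded norm $L$. Applying this inverse to the unit vectors proves the claim.

*Step 2: a union bound.* For every $K$ there is $K'$ such that w.h.p. there is no choice of an operator $\operatorname{cl}$, a $K$-cone $\Sigma$, a ridge set $S$, and disjoint sets $A,B\subseteq Y_{CN}$ with
$$|B|=b,\qquad B\subseteq\operatorname{cl}(A\cup\Sigma)\setminus\langle S\rangle,\qquad|\operatorname{cl}(A\cup\Sigma)\setminus\langle S\rangle|\le nN/K'.$$

Indeed, $\operatorname{cl}_{\mathbb F}$ depends only on the characteristic. By Hadamard's inequality it equals $\operatorname{cl}_{\mathbb Q}$ when the characteristic exceeds $(d+1)^{N/2}$ (compare [HKP]). So there are $e^{O(N)}$ choices for $\operatorname{cl}$, $\Sigma$, $S$ and the positions of $A$ and $B$ in the process. The implied constant does not depend on $K'$.

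Fix these choices and reveal $A$. The probability that $B$ falls into a given set of size at most $nN/K'$ is at most $(2(d+1)/K')^b$. This beats the union bound for large $K'$.

*Step 3: iteration.* Given the $K_i$-cone $\Sigma_i$, apply Lemma 5 to $\operatorname{cl}(Y\cup\Sigma_i)$ with parameter $K_i'$. Add the resulting cone to $\Sigma_i$ to get $\Sigma_{i+1}$, and put $K_{i+1}=K_i+K_i'$.

For some $i\le1/\varepsilon$ we have $|R(\Sigma_{i+1})\setminus R(\Sigma_i)|\le\varepsilon N$. Put $t=i+1$, $S=R(\Sigma_t)$ and $Y'=Y\setminus\langle S\rangle$. The fan $\Sigma'$ of $\Sigma_i$ has at least $|S|-2\varepsilon N$ faces. Steps 1 and 2, together with the monotonicity of $\operatorname{cl}$, give $h_{\mathbb F}(Y'\cup\Sigma')<\varepsilon N$. Hence
$$\operatorname{rank}(Y\cup\Sigma_0)=\operatorname{rank}(Y\cup\Sigma_i)\ge|Y'|+|S|-3\varepsilon N.\qquad∎$$

## 4. Proof of Theorem 1

Take $\Sigma_0=\emptyset$ in (4). Then
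$$h_{\mathbb F}(Y)\le\varphi_Y(R(\Sigma_t))+3\varepsilon N\le h_{\mathbb Q}(Y)+3\varepsilon N,$$
which proves (a).

For (b), fix $c<c'<c_*$ and condition on a typical $Y(c')$. By (LP) it has no large circuit over $\mathbb Q$. Hence it has none over $\mathbb F_q$ unless the prime $q$ divides $|\operatorname{Tor}Y(c')|\le e^{O(N)}$. There are $O(N)$ such primes.

For each of them the nullity is $h=o(N)$, uniformly, by (a). Every circuit is a fundamental circuit of some basis, so there are at most $h\binom{|Y(c')|}h=e^{o(N)}$ circuits. A large circuit lies in $Y(c)$ with conditional probability at most $(c/c')^{\delta_0N}$.

So w.h.p. $Y(c)$ has no large circuit over any field. For every $Y\subseteq Y(c)$ and every $\mathbb F$, the number $h_{\mathbb F}(Y)$ is then the number of simplex boundaries in $Y$. The universal coefficient theorem gives (b). ∎

## 5. Elimination, and the supercritical phase

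Call a matrix with $O(N)$ rows and columns *tame* if it is obtained, by a bounded number of sums and products, from matrices of squared Hilbert–Schmidt norm $O(N)$.

**Lemma 7.** Let $Y$ be a set of faces, and let $\Sigma$ be a $K$-cone with $P$ as in §3. Run $k\ge0$ rounds of collapses using no pivot in $P$, and let $X$ be what remains. Put
$$\Sigma'=\{\sigma_e:e\in (R(X)\cap R(\Sigma))\setminus P\},\qquad r=|P|+|R(X)\setminus R(\Sigma)|.$$
There are unimodular matrices $Q,Q'$ with
$$Q\,[\partial_Y\ \ \partial_{\Sigma'}]\,Q'=I\oplus Z,$$
where $Z$ has at most $r$ nonzero rows and its columns have $\ell^1$-norm at most $d(d+1)$.

If $k,K$ are fixed and $Y$ is good with $O(N)$ faces, then $Q,Q'$ are tame and $|X\setminus\operatorname{core}_kY|=o(N)$.

*Proof.* Order the rows as the pivots, the ridges $e$ indexing $\Sigma'$, and the rest. Order the columns as $Y\setminus X$, $\Sigma'$, $X$. Use the columns of $\Sigma'$ to clear the middle rows of the columns of $X$. Up to signs, the result is
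$$\begin{pmatrix}U&0&0\\ *&I&0\\ *&*&Z\end{pmatrix},\qquad (U-I)^k=0,$$
with $Z$ as claimed. Now multiply on the left by the inverse of the square block triangular matrix with the same first two block columns and last diagonal block $I$.

Tameness follows from $U^{-1}=\sum_{i<k}(I-U)^i$. Finally, $X$ and $\operatorname{core}_kY$ agree beyond distance $2k$ from $P$ in the incidence graph, and degrees are at most $\log n$. ∎

**Lemma 8.** Fix $c_*<c<c'$, and let $R_k=R(\operatorname{core}_kY(c))$. All but $o_k(1)M$ faces of $\langle R_k\rangle$ lie in $\operatorname{cl}_{\mathbb Q}Y(c)$ and have boundary in the integer span of $\partial_{Y(c')}$.

*Proof.* By (Local), there are $(\beta^{d+1}+o_k(1))M$ faces $\sigma\notin Y(c)$ with $\sigma\in\operatorname{core}_k(Y(c)\cup\{\sigma\})$. They include all faces outside $Y(c)$ that lie in $\langle R_k\rangle$ or in $F=\operatorname{cl}_{\mathbb Q}Y(c)$. The first assertion now follows from (LP).

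Each face of $F$ defines an element of $G=\operatorname{Tor}Y(c)$. Let $g=\sum_q\dim G/qG$, summed over primes. The primes above $q_0$ contribute $O(N/\log q_0)$. Each remaining prime contributes $o(N)$ by Theorem 1(a). So $g=o(N)$.

Any sequence in $G$ has a subsequence of length at most $g$ that generates the same subgroup $G'$. To see this, choose generators of $G'/qG'$ for each $q$.

Now take $b+1$ random distinct faces of $F\setminus Y(c)$. By exchangeability, the last lies outside the subgroup generated by the others with probability at most $g/(b+1)$. Since $\Theta(N)$ faces of $F$ arrive between $c$ and $c'$, the second assertion follows. ∎

**Proof of Theorem 2(b).** The subcritical statement is Theorem 1(b).

Fix $\delta>0$. Choose $c_*<c_0<\dots<c_t$ such that
$$c_1<(1+\varepsilon)c_*,\qquad \rho(c_{i+2})-\rho(c_i)\le\delta,\qquad \rho(c_{t-1})\ge1-\delta.$$
Take $k$ large and put $R^i=R(\operatorname{core}_kY(c_i))$.

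By (Local), all but $o(N)$ ridges of $R^i$ lie in at least $\rho_*^dn/2$ faces of $\langle R^i\rangle$. Lemmas 8 and 5 therefore give an $O(1)$-cone $\Sigma^i$ with $|R^i\setminus R(\Sigma^i)|\le\delta N$, whose boundaries lie in the integer span of $\partial_{Y(c_{i+1})}$.

If $Y(c_{i+1})\subseteq Y_m\subseteq Y(c_{i+2})$, apply Lemma 7 to $Y_m$ and $\Sigma^i$. If $Y_m\supseteq Y(c_t)$, apply it with $\Sigma^{t-1}$ and no collapses. In both cases $r\le4\delta N$, and the added columns do not change the cokernel. Thus
$$|\operatorname{Tor}Y_m|\le(d(d+1))^{4\delta N}.\qquad∎$$

**Proof of Theorem 3.** We use the five-vertex Möbius strip, as Mészáros [M3] did for hypertrees. Take a set $A$ of $d-2$ vertices, vertices $v_i$ for $i\in\mathbb Z/5$, and one more vertex $w$. Put
$$\mu=\sum_i[v_i,v_{i+1},v_{i+2},A],\qquad y=\sum_i[v_i,v_{i+1},A].$$
Call the five ridges of $y$ *inner*, and the other ridges of the faces of $\mu$ *outer*. Each face of $\mu$ has two inner ridges. Moreover $\partial\mu=2y+y'$, where $y'$ is supported on outer ridges.

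Suppose that:

- the five faces of $\mu$ lie in $Y(c)$;
- no other face of $Y(c)$ contains an inner ridge;
- $e\cup\{w\}\in\operatorname{cl}_{\mathbb Q}Y(c)$ for every outer ridge $e$.

The cycle $z=\partial(w*y)$ satisfies $2z=\partial\mu-\partial(w*y')$, so its class has finite order. The indicator of the inner ridges is a cocycle mod $2$, and it takes the value $1$ on $z$. So the order is even.

To find this configuration, fix $c_*<c'<c$. By (Local), a fraction at least $\kappa>0$ of the vertex choices have their inner ridges uncovered in $Y(c')$, and have all the faces $e\cup\{w\}$ in $\langle R(\operatorname{core}_kY(c'))\rangle$. Here $\kappa$ does not depend on $k$. By Lemma 8, w.h.p. there are $\Theta(n^{d+3})$ strips with uncovered inner ridges that satisfy the third condition already in $Y(c')$.

Condition on $Y(c')$, and let $W$ count those strips that satisfy the first two conditions in $Y(c)$. Then $\mathbb EW=\Theta(n^{d-2})$. Vertex-disjoint strips give independent events, and any $i\le4$ faces of a strip span more than $i$ vertices. Hence
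$$\operatorname{Var}W=O(\mathbb EW)+o((\mathbb EW)^2).$$
The second moment method finishes the proof. ∎

## 6. The critical tree

Let $\mathbb T=\mathbb T_{c_*}$, let $A$ be its adjacency operator, and let $\nu$ be the expected spectral measure of $A^2$ at a root face. Define
$$\alpha_d=\frac{\rho_*}2\int\log t\,d\nu(t).\tag{5}$$

We use the standard spectral theory of Galton–Watson trees [BLS; LP, §§3–4]. The operator $A$ is almost surely essentially self-adjoint, signs on the edges are irrelevant, and local convergence implies convergence of spectral measures. So, with $\psi(\theta)=\int\log(\theta^2+t)\,d\nu$ and $X=\operatorname{core}_kY(c_*)$, for fixed $\theta>0$ we have
$$N^{-1}\log\det(\theta^2+\partial_X^{\mathsf T}\partial_X)=\rho_*\psi(\theta)+o_k(1).\tag{6}$$

For an edge $vw$ of $\mathbb T$, let $y_{v\to w}$ be the diagonal entry at $v$ of $\theta(\theta^2+A^2)^{-1}$, computed after deleting that edge. The resolvent recursion is
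$$y_{v\to w}=\Big(\theta+\sum_{w'\sim v,\ w'\ne w}y_{w'\to v}\Big)^{-1}.$$
Put
$$D_v=\theta+\sum_{w\sim v}y_{w\to v},\qquad u_v=\frac\theta{D_v},\qquad x_{vw}=\frac{y_{w\to v}}{D_v}=\frac{y_{w\to v}\,y_{v\to w}}{1+y_{w\to v}\,y_{v\to w}}.$$
Then $x_{vw}=x_{wv}$ and $u_v+\sum_wx_{vw}=1$, so $x$ is a fractional matching. Also $u_v$ is the diagonal entry of $\theta^2(\theta^2+A^2)^{-1}$ at $v$. Faces $\sigma$ and ridges $e$ have equal density, so double counting gives $\mathbb Eu_\sigma=\mathbb Eu_e=:u(\theta)$.

**Lemma 9.** As $\theta\to0$, we have $u(\theta)\to0$, and the variables $\log x_{e\sigma}$ are tight.

*Proof.* Write $a=y_{e\to\sigma}$ and $b=y_{\sigma\to e}$. We first show that $\log a$ is tight about its median.

Suppose not. Then along some sequence $\theta\to0$ there are numbers $t$ and $\Gamma\to\infty$ such that $\mathbb P(a\le t/\Gamma)$ and $\mathbb P(a\le t\Gamma)$ tend to the same limit $w\in(0,1)$. Since $\theta/\deg e\le a\le1/\theta$, we have $\theta\ll t\ll1/\theta$.

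Call $a$ *small* if $a\le t$, and call $b$ *big* if $b\ge1/t$. With probability $1-o(1)$, the recursion shows that:

- $b$ is big exactly when all its $d$ inputs are small;
- $a$ is small exactly when one of its inputs is big.

In each case the value differs from its cutoff by a factor tending to infinity. Therefore $\beta w=1-e^{-\mu}$, where $\mu=\lambda_*w^d\in(0,\lambda_*)$.

Ridges receiving at least two big values have density $1-e^{-\mu}(1+\mu)$, relative to $N$. Such a ridge puts weight $1-o(1)$ of $x$ on the faces that send it big values. Each of those faces receives $d+1$ small values. Faces of this kind have density
$$\rho_*w^{d+1}=\frac{\mu(1-e^{-\mu})}{d+1},$$
and each carries total weight at most $1$. Hence
$$\frac{\mu(1-e^{-\mu})}{1-e^{-\mu}(1+\mu)}\ge d+1.$$
The left side is the mean of a $\operatorname{Poisson}(\mu)$ variable conditioned to be at least $2$. It is strictly increasing in $\mu$, so this contradicts (1).

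Let $m_\theta$ be the median of $a$. Along a subsequence where $m_\theta/\theta\to\infty$, we get $u_\sigma\to0$. Along a subsequence where $m_\theta=O(\theta)$, we get $b\to\infty$ and hence $u_e\to0$. So $u(\theta)\to0$.

Finally, $x_{e\sigma}=(1-u_\sigma)\,y_{e\to\sigma}/\sum_{e'}y_{e'\to\sigma}$, so $\log x_{e\sigma}$ is tight. ∎

**Lemma 10.** $\alpha_d>0$.

*Proof.* We use the Bethe formula for matchings (compare [V]):
$$\psi(\theta)=\mathbb E\log D_\sigma+\mathbb E\log D_e-(d+1)\,\mathbb E\log(1+ab).$$
To verify it, note that both sides are $2\log\theta+o(1)$ as $\theta\to\infty$. We may differentiate under the expectations because $|dy/d\theta|\le\theta^{-2}$. The terms containing $dy/d\theta$ cancel, since $b/(1+ab)=1/D_\sigma$ and $a/(1+ab)=1/D_e$. So both sides have derivative $2u(\theta)/\theta$.

Substitute $\log D_v=\sum_wx_{vw}\log(y_{w\to v}/x_{vw})+u_v\log(\theta/u_v)$. This gives
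$$\psi(\theta)\ge\mathbb E\sum_{e\subset\sigma}\chi(x_{e\sigma})+2u(\theta)\log\theta,\qquad\chi(x)=-x\log x+(1-x)\log(1-x).$$

By (3) and Fatou's lemma, $\int_0^1u(\theta)\,d\theta/\theta<\infty$. So $u(\theta)\log\theta\to0$ along some sequence $\theta\to0$. By Lemma 9, along a subsequence, $(x_{e\sigma})_{e\subset\sigma}$ converges in law to a probability vector with $d+1\ge3$ positive entries.

It remains to check that $\sum_i\chi(x_i)>0$ for every such vector. The function $\chi$ is strictly concave on $[0,\frac12]$ and vanishes at both ends. This settles the case where all $x_i\le\frac12$. If $x_0>\frac12$, then $\chi(x_0)=-\chi(\sum_{i\ge1}x_i)$, and strict subadditivity gives the claim. ∎

## 7. The critical core has no proper tight part

**Proposition 11.** For all $\eta,\delta>0$ and all sufficiently large $k$, there is $\varepsilon>0$ such that w.h.p. the following holds for $Y=Y(c_*)$. Every ridge set $S$ with $|\langle S\rangle|\ge\eta M$ and $\varphi_Y(S)\ge-\varepsilon N$ satisfies
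$$|R(\operatorname{core}_kY)\setminus S|\le\delta N.$$

*Proof.* Let $X=\operatorname{core}_kY$ and $S_X=S\cap R(X)$. We may assume $\delta\le\delta_0/3$. Call a face *mixed* if some, but not all, of its ridges lie in $S$.

*Step 1. For any $\delta'>0$, if $k$ is large and $\varepsilon$ is small, then $X$ has fewer than $\delta'N$ mixed faces.*

By Lemma 9, choose $\xi>0$ such that $\mathbb P(\min_{e\subset\sigma}x_{e\sigma}<2\xi)\le\delta'/4$ for all small $\theta$. Put $\varepsilon_1=\xi\delta'/5$. Take $\theta$ small, and approximate $x$ in $L^1$ by a function of a bounded neighbourhood.

For large $k$, this gives nonnegative weights on the incidence graph of $X$ with
$$\sum_v\Big|1-\sum_wx_{vw}\Big|\le\varepsilon_1N.$$
Moreover, all but $\delta'N/3$ faces have all their weights at least $\xi$. Summing the weights at the ridges of $S_X$ gives
$$|S_X|+\varepsilon_1N\ge|X\cap\langle S\rangle|+\xi\,(\#\text{mixed}-\delta'N/3).$$
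Collapsed faces have distinct pivots outside $R(X)$, so $\varphi_X(S_X)\ge\varphi_Y(S)\ge-\varepsilon N$. The claim follows when $\varepsilon\le\varepsilon_1$.

*Step 2. There is $\delta'>0$ such that, for all large $k$, every set that contains at least $\delta N$ ridges of $R(X)$ and misses at least $\delta N$ of them has at least $\delta'N$ mixed faces in $X$.*

Let $X'=\operatorname{core}_kY(c_*-\zeta)$ and $R'=R(X')$. Choose $\zeta>0$ so that $|R(X)\setminus R'|\le\delta N/2$ and $|R'|\ge\rho_*N/2$ for all large $k$. Call $S'\subseteq R'$ *balanced* if both $S'$ and $R'\setminus S'$ have at least $\delta N/2$ elements.

By (Local), for all but $o(N^2)$ pairs of ridges $e,e'$, there are $\Omega(N)$ ridges $e''$, disjoint from both, with the following property. Every ridge inside $e\cup e''$ or $e'\cup e''$, other than $e$ and $e'$, lies in $R'$.

If $e\in S'$ and $e'\in R'\setminus S'$, one of these two vertex sets contains a mixed face. Each face arises from $O(n^{2d-1})$ triples. So every balanced $S'$ has at least $\kappa M$ mixed faces in $\langle R'\rangle$, where $\kappa=\kappa(d,\delta)>0$.

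Every face of $\langle R'\rangle$ that arrives between $c_*-\zeta$ and $c_*$ belongs to $X$. By Chernoff's bound, a given balanced $S'$ acquires at least $\kappa'N$ mixed faces, except with probability $e^{-\kappa'N}$. Here $\kappa'>0$ does not depend on $k$.

A set $S'\subseteq R'$ is determined by its mixed faces in $X'$, its restriction to their ridges, and one bit for each component of $X'$. There are $o_k(1)N$ components, because the limit tree is infinite. So at most $\exp((o_{\delta'}(1)+o_k(1))N)$ sets have fewer than $\delta'N$ mixed faces in $X'$. A union bound proves the claim.

*Step 3. For fixed $k$ and small $\varepsilon$, we have $|S_X|\ge\delta_0N/3$.*

Let $Y^+=Y(c_*+\zeta')$. Choose $\zeta'>0$ so that w.h.p. $|R(\operatorname{core}_kY^+)\setminus R(X)|\le\delta_0N/2$. If some $S$ violates the claim, choose one as a function of $Y$.

Conditionally w.h.p., $\Omega(\eta\zeta'N)$ new faces fall in $\langle S\rangle$. For $\varepsilon$ small this makes $\varphi_{Y^+}(S)>\log n$. So $Y^+\cap\langle S\rangle$ contains a large circuit. This circuit lies in $\operatorname{core}_kY^+$. It has at least as many ridges as its rank, which exceeds $\delta_0N-1$. Hence $|S_X|\ge\delta_0N/3$, a contradiction.

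The three steps together prove the proposition. ∎

## 8. The complex at time $\tau-1$

The next lemma says that the last two faces before the first large circuit is complete are typical.

**Lemma 12.** Let $\mathcal A$ be any deterministic rule that assigns to each complex a set of at most $\eta M$ faces. Then, uniformly in $\mathcal A$,
$$\mathbb P(\sigma_\tau\in\mathcal A(Y_{\tau-1}))+\mathbb P(\sigma_{\tau-1}\in\mathcal A(Y_{\tau-2}))=o_\eta(1).$$

*Proof.* Let $g_m$ be $h_{\mathbb Q}(Y_m)$ minus the number of simplex boundaries in $Y_m$. While $Y_m$ is good, $g_m$ has increments $0$ or $1$, and $\tau$ is the first time it equals $1$.

Suppose $m\le2m_*$, $Y_m$ is good, and $g_m=j\ge1$. Then $Y_m$ has a large circuit. Given the set $Y_m$, the face $\sigma_m$ is uniform in it, so $g_{m-1}=j-1$ with probability bounded below. The transition from $j-1$ to $j$ happens at most once. Hence the expected number of good times $m\le2m_*$ with $g_m\in\{1,2\}$ is $O(1)$. For fixed $J$ this gives
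$$\mathbb P(g_{\tau+J}\le2)=O(1/J)+o(1).\tag{7}$$

Call a complex *ripe* if $J$ independent uniform faces raise its rational rank by less than $J$ with probability at least $1/2$. By submodularity, ripeness is preserved under adding faces.

If $Y_{\tau-2}$ is not ripe, then with conditional probability at least $1/2-o(1)$ the faces $\sigma_{\tau+1},\dots,\sigma_{\tau+J}$ raise its rank by $J$. Since $\operatorname{rank}Y_\tau\le\operatorname{rank}Y_{\tau-2}+1$, this forces $g_{\tau+J}\le2$. So by (7), the first ripe time $\tau'$ is at most $\tau-2$ with probability $1-O(1/J)-o(1)$.

After the stopping time $\tau'$, each block of $J$ faces raises the nullity with conditional probability at least $1/2-o(1)$. W.h.p. none of the next $J^2$ faces completes a simplex boundary, since only $O(N\log n)$ faces can do so. Thus $\tau\le\tau'+J^2$ with probability at least $1-2^{-J}-o(1)$.

For each $i\le J^2$, the probability that $\sigma_{\tau'+i}\in\mathcal A(Y_{\tau'+i-1})$ and $\tau'\le 2m_*$ is at most $2\eta$. The quantity in the lemma is therefore $O(1/J+J^2\eta)+o(1)$. Take $J\approx\eta^{-1/3}$. ∎

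Let $\mathcal A$ be the rational closure when this has at most $\eta M$ faces, and the empty set otherwise. The lemma gives
$$\mathbb P\big(|\operatorname{cl}_{\mathbb Q}Y_{\tau-1}|\le\eta M\big)=o_\eta(1).\tag{8}$$

**From now on, $Y$ denotes $Y_{\tau-1}$ with one face deleted from each simplex boundary.** W.h.p. $Y$ is good, is independent over $\mathbb Q$, and has the same integer span as $Y_{\tau-1}$. It differs from $Y(c_*)$ in $o(N)$ faces, so Proposition 11 applies to it too.

**Corollary 13.** Fix $\eta,\delta>0$ and a sufficiently large $k$. There are $K_0$ and $\varepsilon>0$ such that w.h.p. every set $F$ of at least $\eta M$ faces contains a $K_0$-cone $\Sigma_0$ with the following property. If
$$\operatorname{rank}_{\mathbb Q}(Y\cup\Sigma_0)\le|Y|+\varepsilon N,$$
then there is an $O(1)$-cone $\Sigma$ such that:

- $\partial_\Sigma=\partial_{Y\cup\Sigma_0}Q$ for a tame matrix $Q$;
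- $r\le\delta N$ when Lemma 7 is applied to $Y,\Sigma,k$.

*Proof.* Lemma 5 gives $\Sigma_0$ with $|\langle R(\Sigma_0)\rangle|\ge\eta M/2$. Take $\Sigma=\Sigma_t$ from Proposition 6, using $\operatorname{cl}^L$. Each step of the chain is multiplication by a matrix with $O(N)$ columns of norm at most $L$, so $Q$ is tame. By (4), $\varphi_Y(R(\Sigma))\ge-4\varepsilon N$. Now apply Proposition 11 with $\eta/2$ and $\delta/2$. ∎

## 9. Small singular values

Let $0<s_1\le s_2\le\cdots$ be the singular values of $\partial_Y$.

**Proposition 14.** $\displaystyle\sum_{i\le\varepsilon N}\log^+(1/s_i)=o_\varepsilon(1)N$.

We split the indices into a bounded number of ranges. The last range is controlled by local convergence. Put $D=\lceil\log\log\log n\rceil$ and $\ell=\log D$.

**Lemma 15.** $\displaystyle\sum_{N/\sqrt\ell<i\le\varepsilon N}\log^+(1/s_i)=o_\varepsilon(1)N$.

*Proof.* We first show that $\mathbb EH_{Y(c)}(\theta)$ is within $O(1/D)$ of its limit $H(c,\theta)$, uniformly for $c\le2c_*$ and $\theta\in[1/D,1]$.

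By interlacing, adding a face increases $NH_X(\theta)$ by an amount in $[0,1]$. So deleting all faces that have a ridge of degree above $D$ changes the expectation by $O(e^{-D})$. The remaining Gram matrix has spectrum in $[0,(d+1)D]$. On this interval, a geometric series approximates $\theta^2/(\theta^2+t)$ to within $O(1/D)$ by a polynomial of degree $D^4$.

The diagonal entries of this polynomial are bounded, and they depend on neighbourhoods of radius $O(D^4)$. These neighbourhoods have expected size $n^{o(1)}$. They can be coupled with the Poisson tree with failure probability $n^{-\Omega(1)}$. The same estimates, with the same $D$, hold for all larger values of $n$. This proves the claim. Also, the Efron–Stein inequality gives $\operatorname{Var}H_{Y(c)}(\theta)=O(1/N)$.

By (3), $H_X(1/D)\le h_{\mathbb Q}(X)/N+O(1/\ell)$. By (LP), $H(c,\theta)\ge f(c)-\rho(c)=\Omega(c-c_*)$ for $c>c_*$. So for $c_n=c_*+C/\ell$ with $C$ large, w.h.p. $h_{\mathbb Q}(Y(c_n))\ge N/\ell$. Hence $Y\subseteq Y(c_n)$, and
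$$H_Y\le H_{Y(c_*)}+O(1/\ell).$$

By (3) and Fatou's lemma, $\int_0^1H(c_*,\theta)\,d\theta/\theta<\infty$. In particular $H(c_*,1/D)=O(1/\ell)$. Applying concentration at dyadic values of $\theta$, we get w.h.p.
$$\#\{i:s_i\le\theta\}\le2NH_Y(\theta)\le8NH(c_*,\theta)+O(N/\ell)\qquad(0<\theta\le1).$$
The sum in the lemma is therefore at most
$$N\int_0^1\min(\varepsilon,8H(c_*,\theta))\,\frac{d\theta}\theta=o_\varepsilon(1)N.\qquad∎$$

The other ranges need the global argument. Its first step spreads near-kernel vectors using unique-neighbour expansion, an idea also used in [SSS].

**Lemma 16.** Let $\omega=\omega(n)\le N$ be a deterministic sequence tending to infinity, and put $j=\lceil N/\omega\rceil$. Then
$$\sum_{(j-1)\sqrt\omega<i\le N/\log^3\omega}\log^+(1/s_i)=o(N).$$

*Proof.* Put $\Lambda=\exp(\log^2\omega)$. Every index in the sum is at least $j$. If $s_j>\Lambda^{-2}$, the sum is at most $2N/\log\omega$. So assume $s_j\le\Lambda^{-2}$.

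*Step 1: near-cycles are spread out.* Let $\Pi$ be the orthogonal projection of $\mathbb R^Y$ onto the span of the first $j$ right singular vectors. Put $p_\sigma=\Pi1_\sigma$ and $w_e=\sum_\sigma(\partial_Y)_{e\sigma}\,p_\sigma$. Then
$$\|p_\sigma\|\le1,\qquad\sum_\sigma\|p_\sigma\|^2=j,\qquad\sum_e\|w_e\|^2\le js_j^2.$$
Let $X(t)=\{\sigma:\|p_\sigma\|\ge t\}$. For $t_0=\sqrt{j/(2|Y|)}$ we have $|X(t_0)|\ge j/2$.

Suppose $1/\Lambda\le t\le t_0$ and $|X(t)|\le\delta_0N$. By Lemma 4, $X(t)$ has at least $\gamma|X(t)|$ free ridges. Only $o(j)$ ridges have $\|w_e\|\ge t/2$. By Markov's inequality applied to $Y(2c_*)$, w.h.p. only $o(j)$ ridges have degree above $\Delta=\log^2\omega$.

Each remaining free ridge lies in a face outside $X(t)$ with $\|p_\sigma\|\ge t/(2\Delta)$. Hence
$$|X(t/2\Delta)|\ge\Big(1+\frac\gamma{2(d+1)}\Big)|X(t)|.$$
After $O(\log\omega)$ steps the set has more than $\delta_0N$ faces, and $t$ is still above $1/\Lambda$. Thus $|X(1/\Lambda)|>\delta_0N$.

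*Step 2: many faces are nearly spanned.* Define the *cost* of a face $\sigma$ over a set $X$ as
$$\min\{\|\partial\sigma-\partial x\|:x\in\mathbb R^X,\ \|x\|\le\Lambda\}.$$
For $\sigma\in X(1/\Lambda)$, the vector $z=p_\sigma/\|p_\sigma\|^2$ satisfies $z_\sigma=1$, $\|z\|\le\Lambda$ and $\|\partial z\|\le\Lambda s_j$. So $\sigma$ costs at most $\Lambda s_j$ over $Y_{\tau-1}\setminus\{\sigma\}$.

Let $F$ be the set of all faces of cost at most $\Lambda s_j$ over $Y_{\tau-1}$. Let $\mathcal A(X)$ consist of the $\lfloor\eta M\rfloor$ cheapest faces over $X$. If $|F|<\eta M$, then $\sigma\in\mathcal A(Y_{\tau-1}\setminus\{\sigma\})$ for every $\sigma\in X(1/\Lambda)$.

Given $\tau$ and the set $Y_{\tau-1}$, the face $\sigma_{\tau-1}$ is uniform in that set. Lemma 12 therefore shows that $|F|\ge\eta M$ outside an event of probability $o_\eta(1)$.

*Step 3: comparison with a small integer matrix.* Fix $\delta>0$, and take $\Sigma_0\subseteq F$ from Corollary 13. The deleted faces of $Y_{\tau-1}$ are signed sums of $d+1$ faces of $Y$, with disjoint supports. So the definition of $F$ gives
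$$\partial_{Y\cup\Sigma_0}=\Lambda(\partial_YQ_0+s_jE_0),$$
where $Q_0$ and $E_0$ have squared Hilbert–Schmidt norm $O(N)$.

Beyond the largest $|Y|$, the singular values of $\partial_{Y\cup\Sigma_0}$ have squares summing to $O(N/\Lambda^2)$. By (2), only $o(N)$ of them are nonzero. So the rank hypothesis of Corollary 13 holds. That corollary and Lemma 7 give
$$I\oplus Z=\Lambda(Q_1\partial_YQ_2+s_jQ_3),\tag{9}$$
with $Q_1,Q_2,Q_3$ tame. Here $I\oplus Z$ has rank at least $|Y|$, and $Z$ has rank at most $\delta N$.

A matrix of squared Hilbert–Schmidt norm $O(N)$ is the sum of a matrix of rank at most $j-1$ and a matrix of norm $O(\sqrt\omega)$. By induction, a tame matrix is the sum of a matrix of rank $O(j-1)$ and a matrix of norm $\omega^{O(1)}$. Also, $\partial_Y$ is within $s_i$ in norm of a matrix of rank $|Y|-i$.

So for $i\ge j$, (9) places $I\oplus Z$ within $\Lambda^2s_i$ of a matrix of rank at most $|Y|-i+C(j-1)$, for a fixed integer $C$. Let $t_1\le t_2\le\cdots$ be the nonzero singular values of $I\oplus Z$. For every index $i$ in our sum, it follows that
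$$t_{i-C(j-1)}\le\Lambda^2s_i.$$
By (2) applied to $Z$, the sum is at most
$$\frac{2N\log\Lambda}{\log^3\omega}+\sum_i\log^+\frac1{t_i}\le o(N)+o_\delta(1)N.$$
Since $\eta$ and $\delta$ were arbitrary, the lemma follows. ∎

*Proof of Proposition 14.* Apply Lemma 16 with $\omega_0=N$ and $\omega_{a+1}=\log^6\omega_a$, up to $\omega_4$. The first range starts at $i=1$. The range for $\omega_{a+1}$ has lower endpoint at most $N/\sqrt{\omega_{a+1}}=N/\log^3\omega_a$, so there are no gaps. Finally $\log^3\omega_4\le\sqrt\ell$ for large $n$, so Lemma 15 covers the remaining indices. ∎

## 10. Proof of Theorem 2(a)

**The torsion at time $\tau-1$.** Fix small $\eta,\delta,\theta>0$, and then a large $k$. By (8), with probability $1-o_\eta(1)$ we may apply Corollary 13 to $F=\operatorname{cl}_{\mathbb Q}Y$. Its rank hypothesis is automatic. We obtain a cone $\Sigma\subseteq\operatorname{cl}_{\mathbb Q}Y$, and sets $X,\Sigma'$ as in Lemma 7, with $r\le\delta N$.

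Let $W$ be the real span of the columns of $\partial_X$. Since $X$ is independent,
$$|\operatorname{Tor}Y_{\tau-1}|=|\operatorname{Tor}X|=\frac{\operatorname{vol}X}{\operatorname{covol}(W\cap\mathbb Z^N)}.\tag{10}$$

We first bound the denominator. The boundaries of $\Sigma'$ lie in the span of $\partial_Y$ and vanish on all pivots, so they lie in $W$. Also $\dim W\le|R(X)|\le|\Sigma'|+r$. So $\Sigma'$ extends to a basis of $W$ by adding at most $r$ faces of $X$.

The Gram matrix of $\Sigma'$ is $I+B^{\mathsf T}B$, where $B$ has $|P|=O(n^{d-1})$ rows. Hence $\operatorname{vol}\Sigma'\le(1+dN)^{|P|/2}=e^{o(N)}$. It follows that
$$1\le\operatorname{covol}(W\cap\mathbb Z^N)\le e^{o(N)}(d+1)^{\delta N/2}.\tag{11}$$

For the numerator, interlacing shows that the $i$-th smallest singular value of $\partial_X$ is at least $s_i$. By Proposition 14,
$$0\le\tfrac12\log\det(\theta^2+\partial_X^{\mathsf T}\partial_X)-\log\operatorname{vol}X\le\tfrac12\sum_i\log(1+\theta^2/s_i^2)=o_\theta(1)N.$$

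Adding a face multiplies this determinant by a factor in $[\theta^2,\theta^2+d+1]$. The set $X$ differs from $\operatorname{core}_kY(c_*)$ in $o(N)$ faces, so (6) applies to it. Combine this with (10) and (11). Let $k\to\infty$, and then $\theta,\delta,\eta\to0$. We obtain
$$\log|\operatorname{Tor}Y_{\tau-1}|=(\alpha_d+o(1))N.$$

**The maximum.** By Theorem 2(b), it suffices to consider $|m-m_*|\le\varepsilon N$. For such $m$, put $X_m=\operatorname{core}_kY_m$. Its nullity is at most $\varepsilon N+o(N)$, and it differs from $\operatorname{core}_kY(c_*)$ in $o_\varepsilon(1)N$ faces. So for fixed $\theta$ and $k$, uniformly in $m$,
$$\begin{aligned}\log|\operatorname{Tor}Y_m|&\le\log\operatorname{vol}X_m\\&\le\tfrac12\log\det(\theta^2+\partial_{X_m}^{\mathsf T}\partial_{X_m})+h_{\mathbb Q}(X_m)\log\frac1\theta\\&\le\Big(\frac{\rho_*}2\psi(\theta)+o_k(1)+o_\varepsilon(1)\Big)N.\end{aligned}$$
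Let $\varepsilon\to0$, then $k\to\infty$, then $\theta\to0$. The right side tends to $\alpha_dN$, and $\alpha_d>0$ by Lemma 10. ∎
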